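\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{\Large\bf Bridge number equals meridional rank\\ for knots of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed $n$-dimensional submanifolds of $S^{n+2}$ by means of height functions. For
$n\geq 3$ we prove that the least number of local minima equals the least number of meridians that
generate the group of the complement. This answers the meridional rank question in all these
dimensions, with no assumption on the submanifold or on its group. We deduce it from a trading
theorem for critical points, which holds in any ambient manifold. We then classify bridge balls up
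to isotopy by Nielsen classes of generating systems. The trading theorem fails for $n=2$.
\end{abstract}

\section{Introduction}

The group of a knot in $S^3$ with $b$ local minima is generated by $b$ meridians. Cappell and
Shaneson asked whether, conversely, a knot whose group is generated by $b$ meridians can be placed
with $b$ minima (\cite{Ki}, Problem 1.11). This is the {\it meridional rank question}. A positive
answer is known for many families of classical links (see \cite{BZ1}, \cite{RZ}, \cite{BZ2},
\cite{BBK}). The question makes sense for any submanifold of codimension two, and Joseph and
Pongtanapaisan \cite{JP} have studied it for knotted surfaces in $S^4$.

In higher dimensions the critical points of embeddings have been investigated in \cite{R},
\cite{Ke}, \cite{P}, \cite{S}, \cite{BP}. Codimension two is the delicate case, because critical
points which cancel in the submanifold may be prevented from cancelling by its complement. The
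closest earlier result is due to Kearton \cite{Ke}: for $n>3$, a knotted $n$-sphere whose complement
is algebraically simple has a correspondingly simple presentation by critical levels. It concerns
knots with infinite cyclic group, that is, of meridional rank one. Here we allow every group, every
closed manifold, and also $n=3$.

We work in the smooth category. Let $M\subset S^{n+2}$ be a non-empty closed $n$-dimensional
submanifold, not necessarily connected or orientable. A {\it height function} for $M$ is a Morse
function on $S^{n+2}$ with exactly two critical points, neither on $M$, whose restriction to $M$ is
Morse. The {\it bridge number} $\beta(M)$ is the least number of local minima of such a restriction.
A {\it meridian} is a loop in $S^{n+2}\sm M$ which follows a path to a small normal circle of $M$,
goes once round this circle, and returns along the same path. The {\it meridional rank} $\mu(M)$ is
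the least number of meridians that generate $\pi_1(S^{n+2}\sm M)$.

\begin{thm}[Meridional rank theorem]\label{main}
If $n\geq 3$, then $\beta(M)=\mu(M)$. Moreover, some height function has on $M$ exactly $\mu(M)$
local minima and exactly $\mu(M)$ local maxima.
\end{thm}

To prove this we gather the given meridians in a ball, keep the ball fixed, and remove all minima
outside it. Each of them is exchanged for a critical point of index two. The model is Smale's way of
removing $1$-handles from a cobordism (\cite{Mi}, Theorem 8.1; see also \cite{W}). The attaching
circles of that argument are replaced here by arcs with their ends on $M$.

Section 2 collects the Morse theory of pairs that we need. In Section 3 we prove the trading theorem
(Theorem 2). In Section 4 we use it to determine the possible positions of a submanifold with
respect to a handlebody in any closed manifold (Theorem 3), and we prove Theorem 1. Section 5
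contains the classification of bridge balls (Theorem 4). Section 6 treats cobordisms and shows why
the method stops at $n=3$. We do not settle the meridional rank question for $n=1$ or $n=2$.

\section{Morse functions on pairs}

By a {\it pair} $(W,M)$ we mean a compact connected $(n+2)$-manifold $W$ with a compact
$n$-dimensional submanifold $M$, which meets $\partial W$ transversally in $\partial M$. We write
$\partial W=V_-\sqcup V_+$, where $V_-$ and $V_+$ are closed manifolds, possibly empty.

\begin{defn}
A {\it Morse function on the pair} is a Morse function $F$ on $W$, without critical points on
$M\cup\partial W$, such that $F|_M$ is Morse. If non-empty, $V_-$ and $V_+$ are required to be its
lowest and highest levels. The critical points of $F$ are called {\it outer}, and those of $F|_M$
{\it inner}. An outer point $p$ of index $k$ has {\it weight} $w(p)=k$. An inner point of index $k$
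has weight $w(p)=k+1$.
\end{defn}

From now on `critical point' covers both kinds, and distinct critical points have distinct values.
The points of weight $1$ are the outer points of index $1$ and the local minima on $M$. A level
containing no critical point is {\it regular}, and the region between two regular levels is a
{\it slab}.

The next notion is due to Sharpe \cite{S}; see also \cite{BP}, Section 3.

\begin{defn}
A {\it field} for $F$ is a vector field $\xi$ on $W$, tangent to $M$, with $\xi F>0$ away from the
critical points. Near an outer point it has the usual linear form of \cite{Mi}. Near an inner point
$p$ of index $k$ there are coordinates $(x_1,\dots,x_n,y_1,y_2)$ in which $M=\{y_1=y_2=0\}$ and
\begin{align*}
F&=F(p)-x_1^2-\dots-x_k^2+x_{k+1}^2+\dots+x_n^2+y_1,\\
\xi&=(-x_1,\dots,-x_k,\ x_{k+1},\dots,x_n,\ y_1^2+y_2^2,\ 0).
\end{align*}
\end{defn}

Fields exist by a partition of unity. Let $S(p)$ and $U(p)$ be the {\it stable} and {\it unstable}
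sets of $p$, consisting of the points which flow to $p$ in forward and in backward time respectively.
For an outer point these sets miss $M$. For an inner point they are the membranes of Perron
\cite{P}, given near $p$ by
\[
\{x_{k+1}=\dots=x_n=y_2=0,\ y_1\leq 0\},\qquad \{x_1=\dots=x_k=y_2=0,\ y_1\geq 0\}.
\]
So, for a critical point of either kind,
\begin{equation}\label{dim1}
\dim (S(p)\sm M)=w(p),\qquad \dim (U(p)\sm M)=n+2-w(p),
\end{equation}
and for an inner point
\begin{equation}\label{dim2}
\dim (S(p)\cap M)=w(p)-1,\qquad \dim (U(p)\cap M)=n+1-w(p).
\end{equation}
The intersection of one of these sets with a regular level is called its {\it trace}. On a level
next to $p$ the trace is a sphere if $p$ is outer. If $p$ is inner, it is a disc which meets $M$
exactly in its boundary and is not tangent to $M$ there.

\begin{lem}\label{moves}
Let $n\geq 3$, and let $V$ be a regular level in the interior of $W$.
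\begin{itemize}
\item[\rm (a)] Let $\phi_s$ be an isotopy of $(V,V\cap M)$ with $\phi_0=\mathrm{id}$. One can change
$\xi$ in a thin collar above $V$ so that the traces of the stable sets on $V$ are replaced by their
images under $\phi_1$.
\item[\rm (b)] If a slab contains exactly two critical points, and no trajectory joins them, one can
change $F$ inside the slab so as to reverse their order, keeping the same field.
\item[\rm (c)] Let $C\subset V$ be a small ball, which either misses $M$ or meets it in a standard
$(n-1)$-disc. One can change $F$ and $\xi$ just above $C$ so as to create a point $q$ of weight $2$
and, above it, a point of weight $3$. These are outer in the first case and inner in the second. The
trace of $S(q)$ on $V$ lies in $C$.
\item[\rm (d)] Let a slab contain exactly two critical points $p,q$, of the same kind, with
$w(q)=w(p)+1$. Suppose that exactly one trajectory of $\xi$ runs from $p$ to $q$. In the outer case
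suppose that $U(p)$ and $S(q)$ are transverse along it. In the inner case suppose that it lies in
$M$, and that $U(p)\cap M$ and $S(q)\cap M$ are transverse in $M$. Then one can change $F$ inside the
slab so that no critical point remains there.
\end{itemize}
\end{lem}

\begin{proof}
These are the usual modifications of \cite{Mi}, in the form for embeddings given in \cite{P},
\cite{S}, \cite{BP}. For (a), identify the collar with $(V,V\cap M)\times[0,1]$ by the flow and insert
the isotopy in this product.

For (b), call the points $p$ and $q$. In the slab the sets $S(p)\cup U(p)$ and $S(q)\cup U(q)$ are
compact and disjoint. So there is a smooth function $\lambda$, constant on trajectories, which equals
$0$ near the first set and $1$ near the second. As in \cite{Mi}, Theorem 4.1, we replace $F$ by
$\Phi(F,\lambda)$. Here $\Phi$ has positive derivative in its first variable, leaves $F$ unchanged
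near the boundary of the slab, and adds suitable constants to $F$ near $p$ and $q$.

The outer case of (c) is \cite{Mi}, Lemma 8.2. In the inner case take coordinates
$(u,t,y)\in\R^{n-1}\times\R\times\R^2$ in a box above $C$, such that $M=\{y=0\}$, the function $F$ is
an increasing function of $t$, and $\xi$ is a positive multiple of $\partial/\partial t$. Let
$P=\{|u|<1,\ |t|<1\}$. The same lemma gives a Morse function $g(u,t)$, equal to $t$ outside a compact
subset of $P$, with just two critical points, one of index $1$ and a higher one of index $2$. It has
no local extremum, so $|g|<1$ on $P$. Let $\chi(u,t)$ have compact support and equal $1$ on $P$. Move
$M$ first through the embeddings $(u,t,st\chi,0)$ and then through
\[
(u,t)\longmapsto (u,\ (1-s)t+sg(u,t),\ t\chi(u,t),\ 0),\qquad 0\leq s\leq 1.
\]
These are embeddings. Indeed, the first two entries tell whether $(u,t)\in P$, and $t$ is the third
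entry on $P$ and the second entry off $P$. Extend this motion to an isotopy supported in the box, and
pull $F$ back. Choose a new field equal to $\xi$ near the boundary of the box. No trajectory crosses
the sides of the box, so the trace of $S(q)$ lies in $C$.

Part (d) is \cite{Mi}, Theorem 5.4, in the outer case. In the inner case the slab has no outer point,
so it is a product, and (d) is the Elementary Cancellation Theorem of \cite{BP}. Both theorems alter
$\xi$ only near the given trajectory. The result is a nowhere vanishing field, still tangent to $M$,
all of whose trajectories cross the slab. The slab is therefore a product of pairs.
\end{proof}

We say that $(F,\xi)$ is {\it ordered} if points of greater weight lie higher, and no trajectory
joins two distinct points of equal weight.

\begin{lem}\label{order}
One can make $(F,\xi)$ ordered without changing the critical points, their kinds or their weights.
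\end{lem}

\begin{proof}
Let $p$ lie below $q$, with $w(p)\geq w(q)$, and let $V$ be a level just below $q$. By (\ref{dim1})
the dimensions of the traces of $U(p)$ and $S(q)$ add up to at most $n$, while $\dim V=n+1$. By
(\ref{dim2}) the dimensions of their parts in $M$ add up to at most $n-2$, while
$\dim(V\cap M)=n-1$. So Lemma \ref{moves}(a), with a generic isotopy, removes the trajectories from
all such points $p$ to $q$. We do this for every $q$, from the lowest upwards, and then we sort the
points by Lemma \ref{moves}(b).
\end{proof}

To handle paths which end on $M$, we replace $M$ by the circle bundle $T$ of its normal rays. This
gives a compact manifold $\widehat W$ with $\widehat W\sm T=W\sm M$, a copy of the exterior of $M$.
For $X\subset W$ we write $\widehat X$ for its preimage in $\widehat W$. Since $\xi$ is tangent to
$M$, its flow lifts to $\widehat W$ and preserves $T$.

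\begin{lem}\label{retract}
Let $V$ be a regular level. Let $X$ be the union of the stable sets of the critical points below $V$
and the unstable sets of those above $V$. Then $X$ is closed and misses $V$, and
$\widehat W\sm\widehat X$ deformation retracts onto $\widehat V$ by a deformation preserving $T$.
\end{lem}

\begin{proof}
A point below $V$ flows upwards either to $V$ or to a critical point below $V$. The corresponding
statement holds for points above $V$. So $W\sm X$ is the set of points whose trajectories meet $V$.
This set is open, and the flow provides the deformation.
\end{proof}

\section{The trading theorem}

We shall cancel a point of weight $1$ against a new point of weight $2$. The stable set of the new
point has a one-dimensional trace, and we need to know which positions this trace can take.

\begin{defn}
A {\it curve} in a regular level $V$ is either an embedded circle in $V\sm M$, or an embedded arc in
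$V$ which meets $M$ exactly in its two endpoints and is not tangent to $M$ there. A curve lifts to
$\widehat V$. A circle is {\it trivial in $W$} if it is null-homotopic in $\widehat W$. An arc is
{\it trivial in $W$} if its lift is homotopic in $\widehat W$, with fixed endpoints, to a path in
$T$. Curves {\it trivial in $V$} are defined in the same way, using $\widehat V$ and
$T\cap\widehat V$.
\end{defn}

\begin{lem}\label{level}
Let $n\geq 3$, let $(F,\xi)$ be ordered, and let the regular level $V$ separate the points of weight
at most $2$ from those of weight at least $3$. Then a curve in $V$ which is trivial in $W$ is trivial
in $V$.
\end{lem}

\begin{proof}
Let $X$ be as in Lemma \ref{retract}. By (\ref{dim1}), $X\sm M$ is a union of stable sets of
dimension at most $2$ and unstable sets of dimension at most $n-1$. As $n\geq3$, all of them have
codimension at least $3$ in $W$. By (\ref{dim2}), the pieces of $X\cap M$ have dimension at most $1$
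or at most $n-2$ respectively. So $\widehat X\cap T$ has codimension at least $2$ in $T$.

The triviality of the curve is expressed by a map $h:D^2\to\widehat W$. For a circle,
$h|_{\partial D^2}$ is the curve. For an arc, one half of $\partial D^2$ maps to the lifted curve and
the other half to $T$. By general position we first move this second half off $\widehat X$ inside
$T$, keeping its endpoints fixed. Since $\widehat X$ is closed, $h$ now misses it near
$\partial D^2$. We then push the interior of the disc off $T$ and, again by general position, off
$\widehat X$. Composing $h$ with the retraction of Lemma \ref{retract} shows that the curve is trivial
in $V$.
\end{proof}

\begin{lem}\label{isot}
Let $n\geq3$, and let $a,c$ be curves which are trivial in $V$. Suppose that they are circles in the
same component of $V$, or arcs with their ends on the same component of $V\cap M$. Then an isotopy of
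$(V,V\cap M)$ carries $c$ to $a$.
\end{lem}

\begin{proof}
Two such circles are homotopic in $V\sm M$. The lifts of two such arcs are homotopic through paths
with ends on $T\cap\widehat V$, because both shrink to points of the same component of
$T\cap\widehat V$. We may assume that the intermediate paths meet $T$ only at their ends, and
transversally.

Make the homotopy generic. Since $\dim V=n+1\geq4$, it consists of embeddings. Since
$\dim(V\cap M)=n-1\geq2$, the two ends of an arc lie over distinct points of $M$ at all times. So we
have an isotopy through curves in $V$. At the endpoints its velocity is tangent to $V\cap M$, while
the arcs are not. Hence the velocity extends to a time-dependent vector field on $V$ which is tangent
to $V\cap M$, and we integrate this field.
\end{proof}

\begin{thm}[Trading theorem]\label{trade}
Let $n\geq3$, and let $(W,M)$ be a pair such that
\begin{itemize}
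\item[\rm (i)] $V_-$ is non-empty and connected, and it meets every component of $M$;
\item[\rm (ii)] $\pi_1(V_-\sm M)\to\pi_1(W\sm M)$ is onto.
\end{itemize}
Let $F$ be a Morse function on the pair with no point of weight $0$. Then there is a Morse function
on the pair, equal to $F$ near $\partial W$, in which every point of weight $1$ has been replaced by
a point of weight $3$ of the same kind. Apart from this, the number of points of each kind and weight
is unchanged.
\end{thm}

\begin{proof}
The hypotheses (i) and (ii) do not involve $F$, so it is enough to replace one point $p$ of weight
$1$. Make $(F,\xi)$ ordered. For $j=1,2$ let $V_j$ be a regular level which separates the weights at
most $j$ from the greater ones.

\medskip
\noindent{\it Step 1. A trivial curve which meets $U(p)$ once.} \ The unstable sets of the points of
weight $1$ have disjoint compact traces on $V_1$, each an $n$-sphere or an $n$-disc. Let $O\subset V_1$
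be the complement of these traces. There is no point of weight $0$, so the flow identifies $O$ with
$V_-$ minus the traces of the stable sets of the points of weight $1$. These last traces form a
finite subset of $V_-\sm M$. Therefore, by (i) and (ii), $\widehat O$ is connected, it meets every
component of $T$, and
\begin{equation}\label{onto}
\pi_1(\widehat O)\longrightarrow\pi_1(\widehat W)\quad\mbox{is onto.}
\end{equation}

Suppose that $p$ is outer. Take a short arc in $V_1$ which crosses the sphere $U(p)\cap V_1$ once,
transversally, and join its ends by a path in $O\sm M$. By (\ref{onto}) we can choose this path so
that the resulting loop $a_1$ is null-homotopic in $\widehat W$.

Suppose that $p$ is inner. Then $D=U(p)\cap V_1$ is an $n$-disc, and $\partial D$ is a component of
$V_1\cap M$. Let $T_0$ be the component of $T$ lying over the component of $M$ that contains $p$.
Take a short arc which leaves $\partial D$ in a normal direction different from that of $D$. Apart
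from its initial point it lies in $O$. Prolong its lift by a path in $\widehat O$ to a point of
$\widehat O\cap T_0$. We obtain a path $a_1$ with both ends on $T_0$, and we close it up by a path in
$T_0$. By (\ref{onto}) we can insert in $a_1$ a loop of $\widehat O$ so that the closed path becomes
null-homotopic in $\widehat W$.

In both cases a small perturbation makes $a_1$ a curve in $V_1$ which is trivial in $W$ and meets
$U(p)$ in exactly one point. This point is a transverse crossing if $p$ is outer, and an endpoint if
$p$ is inner.

\medskip
\noindent{\it Step 2. Raising the curve.} \ The stable sets of the points of weight $2$ have as
traces on $V_1$ finitely many curves. By general position, in $V_1\cap M$ and then in $V_1$, we may
assume that $a_1$ misses them. So the flow carries $a_1$ to a curve $a_2$ in $V_2$. This curve is
trivial in $W$, and by Lemma \ref{level} it is trivial in $V_2$.

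\medskip
\noindent{\it Step 3. A new critical point.} \ Choose a small ball $C\subset V_2$, centred at a point
of $a_2$ if $p$ is outer, and at an endpoint of $a_2$ if $p$ is inner. By Lemma \ref{moves}(c) we
create above $C$ two points $q,q'$ of weights $2,3$, of the same kind as $p$. The trace $c$ of $S(q)$
on $V_2$ is a curve in $C$. In the outer case $c$ is a circle and $\widehat C$ is a ball. In the
inner case $c$ is an arc and $\widehat C$ deformation retracts onto $T\cap\widehat C$. So $c$ is
trivial in $V_2$. By Lemma \ref{isot} and Lemma \ref{moves}(a) we can change the field above $V_2$ so
that the trace of $S(q)$ on $V_2$ becomes $a_2$.

\medskip
\noindent{\it Step 4. Cancellation.} \ Every non-constant trajectory which ends at $q$ now passes
through $a_1$. In particular, none of them starts at a point of weight $2$. By Lemma \ref{moves}(b)
we make $q$ the lowest point of weight $2$ and $p$ the highest point of weight $1$, without changing
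the field. There is then a slab which contains only $p$ and $q$.

The trajectories from $p$ to $q$ correspond to the points of $a_1\cap U(p)$, so there is exactly
one. In the outer case the intersection is transverse by Step 1. In the inner case the trajectory
passes through an endpoint of $a_1$, so it lies in $M$. Transversality in $M$ is then automatic,
because $U(p)\cap M$ is open in $M$. Thus Lemma \ref{moves}(d) removes $p$ and $q$, and $q'$ has taken
the place of $p$.
\end{proof}

\begin{rem}\label{noouter}
If $F$ has no outer points, then neither has the new function. This is what allows us to stay among
height functions on the sphere.
\end{rem}

\section{Algebraic description of the bridge number}

Let $N$ be a closed connected $(n+2)$-manifold, let $M\subset N$ be a closed $n$-dimensional
submanifold, and put $G=\pi_1(N\sm M)$. Throughout this section $n\geq3$. We first describe the part
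of $N$ that will be kept fixed.

\begin{defn}
A {\it star} is a union of $b$ embedded arcs which run from a common point of $N\sm M$ to distinct
points of $M$. The arcs are otherwise disjoint from each other and from $M$, and they are not tangent
to each other or to $M$. A {\it trivial ball with $b$ discs} is a regular neighbourhood of a star in
the pair $(N,M)$.
\end{defn}

A star determines its trivial ball $B$ up to an isotopy preserving $M$. By pulling $M$ along the
arcs we can picture $B$ as a round ball which meets $M$ in $b$ disjoint flat discs, the star being
formed by the perpendiculars from the centre. So $\pi_1(B\sm M)$ is free on the $b$ meridians given
by the arcs. The squared distance from the centre is a Morse function on $(B,B\cap M)$ with one outer
minimum, $b$ inner minima and no other critical point. Conversely, suppose that a sublevel set
contains just these critical points, and that the field is ordered. Then their stable sets form a
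star, and the backward flow exhibits the sublevel set as a regular neighbourhood of this star.

\begin{defn}
A Morse function on $(N,M)$ has {\it type} $(g,b)$ if it has exactly one outer point of index $0$,
exactly $g$ outer points of index $1$, and exactly $b$ inner minima.
\end{defn}

When such a function is ordered, the points of weight at most $1$ lie in a handlebody of genus $g$
which meets $M$ in $b$ trivial discs.

\begin{thm}[Positions with respect to a handlebody]\label{type}
The pair $(N,M)$ has a Morse function of type $(g,b)$ if and only if $G$ is generated by $g$ elements
together with $b$ meridians, among which there is a meridian of every component of $M$.
\end{thm}

\begin{proof}
Let $F$ have type $(g,b)$. Make it ordered, and let $H$ be a sublevel set containing exactly the
points of weight at most $1$. The unstable sets of the other points have codimension at least $2$, so
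by Lemma \ref{retract} the map $\pi_1(H\sm M)\to G$ is onto. The unstable sets of the points of
weight $1$ meet $H\sm M$ in $g+b$ disjoint contractible hypersurfaces. Their complement flows back to
the outer minimum, so it is contractible. Hence $\pi_1(H\sm M)$ is generated by $g+b$ loops, each
crossing one of these hypersurfaces once. For an inner minimum we can use the meridian
$\{x=0,\ |y|=\varepsilon\}$. Every component of $M$ contains a minimum, so the condition is necessary.

Conversely, suppose that generators are given. By general position the paths of the $b$ meridians
form a star. Let $B$ be its trivial ball. Attach to $B$ thin $1$-handles in $N\sm M$ along loops
representing the other $g$ generators, and call the result $H$. Then $\pi_1(H\sm M)\to G$ is onto.
The function on $B$ extends over $H$, with $\partial H$ as its highest level and with $g$ further
critical points, all outer of index $1$.

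All stable sets in $H$ have dimension at most $1$. So Lemma \ref{retract} shows that $\partial H$ is
connected and that
\begin{equation}\label{iso}
\pi_1(\partial H\sm M)\longrightarrow\pi_1(H\sm M)\quad\mbox{is an isomorphism.}
\end{equation}
Let $W=N\sm\operatorname{int}H$ and $V_-=\partial H$. By (\ref{iso}) and van Kampen's theorem,
$\pi_1(W\sm M)\to G$ is an isomorphism. Therefore $(W,W\cap M)$ satisfies (i) and (ii) of
Theorem \ref{trade}. As $W$ is connected and $V_-$ is non-empty, there is a Morse function on $W$
with no point of index $0$, and after a perturbation it is a Morse function on the pair.
Theorem \ref{trade} removes its points of weight $1$. Together with the function on $H$ it gives a
function of type $(g,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A height function with $b$ inner minima has type $(0,b)$, so $\mu(M)\leq\beta(M)$ by
Theorem \ref{type}.

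Now take any $b$ meridians which generate $G$. By Alexander duality, the meridians of the components
of $M$ form a basis of $H_1(S^{n+2}\sm M;\Z/2)$. So every component is represented among the $b$
given ones. Let $B$ be a trivial ball carrying these meridians. Let $B'$ be a second trivial ball,
disjoint from $B$, made from a parallel copy of the same star. The complement $W$ of their interiors
is diffeomorphic to $S^{n+1}\times[0,1]$. So the pair $(W,W\cap M)$ has a Morse function $F$ without
outer points, with $V_-=\partial B$ and $V_+=\partial B'$.

By (\ref{iso}), applied to both balls, $\pi_1(W\sm M)\cong G$. Hence the hypotheses of
Theorem \ref{trade} hold for $V_-$, and also with $V_+$ in its place. We apply the theorem to $F$ and
remove the inner minima. We then apply it to $-F$ and remove the inner maxima. The points created by
the second application have index $n-2\geq1$ for $F|_M$, so no minimum reappears. By
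Remark \ref{noouter} there are still no outer points. Extending $F$ over $B$ and $B'$, we obtain a
height function with exactly $b$ minima and $b$ maxima on $M$. It remains to take $b=\mu(M)$.
\end{proof}

\begin{rem}
The same numbers of critical points are attained by a linear function on an isotopic copy of $M$ in
$\R^{n+2}$. Indeed, let $F$ be a height function. By Sard's theorem, some gradient line of $F$ from
the minimum to the maximum misses $M$. The complement of its closure is diffeomorphic to $\R^{n+2}$,
preserving orientation, so that the levels of $F$ become the horizontal hyperplanes. By the disc
theorem the image of $M$ is isotopic to $M$.
\end{rem}

Artin spinning preserves the group of a knot and its meridians. So Theorem \ref{main} has the
following consequences.

\begin{cor}
For $n\geq3$ we have $\beta(M)=1$ if and only if the group of $M$ is cyclic. Spinning a knot of
dimension at least $3$ does not change its bridge number. The meridional rank of a classical knot is
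the bridge number of the $3$-knot obtained by spinning it twice.
\end{cor}

In particular, the question of Cappell and Shaneson has a positive answer for a classical knot
exactly when spinning it twice preserves its bridge number.

\section{On the uniqueness of bridge positions}

We return to $M\subset S^{n+2}$, with $n\geq3$. Having found the least number of minima, we may ask:
\begin{itemize}
\item[(1)] in how many ways can $M$ be placed with $b$ minima?
\item[(2)] how are two such positions related?
\end{itemize}
We answer both questions for the part of the position that contains the minima.

\begin{defn}
A {\it bridge ball} is a sublevel set of a height function which contains the outer minimum and all
inner minima, and no other critical point. Two bridge balls are {\it equivalent} if an isotopy of
$S^{n+2}$ preserving $M$ carries one to the other.
\end{defn}

The proofs in Section 4 show that {\it the bridge balls are precisely the trivial balls $B$ for which
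$\pi_1(B\sm M)\to G$ is onto}.

Let $Q$ be the set of homotopy classes of paths in the exterior of $M$ from the base point to $T$,
the endpoint being free to move in $T$. For oriented $M$ this is the fundamental quandle of Joyce and
Matveev. The group $G$ acts on $Q$ by concatenation, with one orbit for each component of $M$. Every
$x\in Q$ defines a meridian $m(x)$, up to inversion, and $m(x)x=x$.

\begin{defn}
A {\it generating system} is a tuple $(x_1,\dots,x_b)$ in $Q$ whose meridians generate $G$. Two
systems are {\it Nielsen equivalent} if they are related by permutations and by moves
\[
x_i\longmapsto m(x_j)^{\pm1}x_i\qquad (j\neq i).
\]
\end{defn}

Nielsen classes are a familiar means of telling splittings of $3$-manifolds apart (see \cite{LM}).
In our dimensions they are a complete invariant.

\begin{thm}[Classification of bridge balls]\label{class}
The equivalence classes of bridge balls with $b$ discs correspond bijectively to the Nielsen classes
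of generating systems of length $b$.
\end{thm}

\begin{proof}
Let $\mathbf x=(x_1,\dots,x_b)$ be a generating system. The elements $g\in G$ for which $g\mathbf x$
is Nielsen equivalent to $\mathbf x$ form a subgroup. It contains each $m(x_j)$, since $m(x_j)$ fixes
$x_j$, and so it is all of $G$. Hence the star of a bridge ball defines a Nielsen class, whatever path
is used to join its centre to the base point.

We check that this class depends only on the ball $B$. Put the base point in $B$ and orient the
normal bundles of the discs. Let $\mathbf x$ and $\mathbf x'$ come from two stars of which $B$ is a
regular neighbourhood. After a permutation, $x_i'=g_ix_i$ with $g_i$ in the free group
$\pi_1(B\sm M)$. Both $(m(x_i))$ and $(g_im(x_i)g_i^{-1})$ are bases of this group. Now the
automorphisms of a free group which send each basis element to a conjugate of itself are generated
by those which conjugate one basis element by another (\cite{H}; see also \cite{Mc}). So a sequence of
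Nielsen moves takes $\mathbf x$ to a system with the same meridians as $\mathbf x'$. The centralizer
of $m(x_i)$ in the free group is generated by $m(x_i)$, which fixes $x_i$. Thus a path in $B$ is
determined by its meridian, and the system we have reached is $\mathbf x'$.

We therefore have a map from classes of bridge balls to Nielsen classes. It is onto, because every
generating system is represented by a star, and the trivial ball of this star is a bridge ball.

To see that it is injective, we realize a Nielsen move without changing the ball. Let $\mathbf x$ be
given by the stable sets of the inner minima $p_1,\dots,p_b$ in $B$. By Lemma \ref{moves}(b) we make
$p_i$ the highest of them. On a level $V$ just below $p_i$ the trace of $S(p_i)$ is one point of
$V\sm M$. The group $\pi_1(V\sm M)$ is generated by the $m(x_j)$ with $j\neq i$. Using
Lemma \ref{moves}(a), we drag this point round a loop representing $m(x_j)^{\pm1}$. The stable sets of
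the new field form another star of $B$, and its system differs from $\mathbf x$ by the required move.

So two bridge balls with the same Nielsen class have stars which are homotopic, with their ends
moving on $M$. By general position, as in Lemma \ref{isot}, the stars are related by an isotopy
preserving $M$. Their regular neighbourhoods are then equivalent.
\end{proof}

To {\it stabilize} a bridge ball is to add to its star a parallel copy of one of the arcs. This
repeats one entry of the generating system. The second question is answered as follows.

\begin{cor}
Two bridge balls with $b$ and $b'$ discs have equivalent stabilizations with $b+b'$ discs. If the
group of $M$ is cyclic, there is exactly one class of bridge balls with $b$ discs for each $b\geq1$.
\end{cor}

\begin{proof}
Let $\mathbf x$ and $\mathbf x'$ be systems of the two balls. For each entry $x'_k$, repeat an entry
of $\mathbf x$ in the same $G$-orbit. The meridians of $\mathbf x$ generate $G$, so Nielsen moves turn
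the repeated entry into $x'_k$. Thus a stabilization of the first ball has the system
$(\mathbf x,\mathbf x')$. By symmetry the same is true of the second ball, and Theorem \ref{class}
applies. If $G$ is cyclic, then $M$ is connected and a meridian generates $G$, so $Q$ has only one
element.
\end{proof}

\section{Cobordisms}

Theorem \ref{trade} also applies to embedded cobordisms. A concordance between classical knots is
called ribbon if it has no local maxima, and the group of its upper end then maps onto the group of
the concordance \cite{G}. From dimension three on, this necessary condition is sufficient.

\begin{cor}\label{rib}
Let $n\geq3$, let $Z$ be a closed connected $(n+1)$-manifold, and let $(Z\times[0,1],M)$ be a pair
with $V_+=Z\times\{1\}$. It has a Morse function with no outer points and no inner maxima if and only
if every component of $M$ meets $V_+$ and the map
\[
\pi_1(V_+\sm M)\longrightarrow\pi_1\big((Z\times[0,1])\sm M\big)
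\]
is onto.
\end{cor}

\begin{proof}
If $F$ is such a function, then every component of $M$ reaches $V_+$. Moreover, all critical points
of $-F$ have weight at least $2$, so Lemma \ref{retract} pushes every loop into $V_+\sm M$.
Conversely, let $F$ be a small perturbation of the projection to $[0,1]$, and apply
Theorem \ref{trade} and Remark \ref{noouter} to $-F$.
\end{proof}

\begin{rem}
Corollary \ref{rib}, and hence Theorem \ref{trade}, is false for $n=2$. Let $A$ be a concordance from
a non-trivial slice knot $K$ up to the unknot. Taking untwisted Whitehead doubles along $A$ gives a
concordance $M$ from the double of $K$ up to the unknot. The longitude of $A$ is trivial in the group
of $A$. Killing it in the group of the Whitehead pattern gives $\Z$, and also kills the meridian of
$A$, which normally generates the group of $A$. So the group of $M$ is $\Z$, and the algebraic
condition of Corollary \ref{rib} holds. But the group of the lower end of a ribbon concordance injects
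into the group of the concordance (\cite{G}, Lemma 3.1), and the double of $K$ is a non-trivial knot.
Therefore the local maxima of $M$ cannot be removed.

This example has boundary, so it does not decide whether $\beta=\mu$ for closed surfaces in $S^4$.
\end{rem}

\end{document}
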